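\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[mathscr]{euscript}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem*{example*}{Example}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\sL}{\mathscr{L}}
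\newcommand{\sO}{\mathscr{O}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\ad}{ad}

\title{Places of a field and the unstable homology of special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multiplicative group of a field $F$ acts on the homology of $\SL_n(F)$. We prove, rationally and at almost all primes, that every character occurring in a degree $d<2n$ comes from a single place of $F$, possibly with ordered residue field. This range is optimal for even $n$. A character of order $n$ coming from a valuation does not occur below degree $2n-1$, and in that degree it contributes the weight $n$ part of the Goncharov Lie coalgebra of the residue field. Both results follow from a computation of the first homology of $\SL_n(F)$ with coefficients in the double Steinberg module.
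\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Conjugation by $\GL_n(F)$ makes the homology of the special linear group of a field $F$ into a module over $F^\times/(F^\times)^n$. Once $n$ is inverted, the coinvariants carry the same information as the homology of $\GL_n(F)$, so this action holds everything that is particular to special linear groups. For infinite fields, the stability theorems of Hutchinson--Tao and Schlichting \cite{HT,Sch} control it in degrees $d\le n$: it is trivial for $d<n$, and is governed by the Grothendieck--Witt ring for $d=n$. For $(n,d)=(2,3)$, Hutchinson found that valuations contribute as well, through the scissors congruence groups of their residue fields \cite{Hut13,Hut21}. For $n\geq 3$ and $d>n$ we know of no description of the action for general fields.

Galatius, Kupers, and Randal-Williams went beyond the stable range for general linear groups by means of the double Steinberg module $\St^2_n(F)=\St_n(F)\otimes\St_n(F)$ \cite{GKRW}. Abdelnaim, Chan, Kupers, Sroka, and Scalamandre began the corresponding program for special linear groups \cite{ACKSS}. They studied $H_0(\SL_n(F);\St_n^2(F))$, and left the consequences for the homology of $\SL_n(F)$ open.

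\medskip

We study $H_1(\SL_n(F);\St^2_n(F))$, and use it to control the action in all degrees $d<2n$. Fix $n\geq2$ and an algebraically closed coefficient field $k$ whose characteristic is either zero, or greater than $n+1$ and different from that of $F$. All Steinberg modules have coefficients in $k$. For a character $\chi\colon F^\times\to k^\times$ and a $k[F^\times/(F^\times)^n]$-module $N$ we put
\[N_\chi\coloneqq(N\otimes\chi)_{F^\times},\]
and say that $\chi$ \emph{occurs} in $N$ if $N_\chi\neq0$. The $N_\chi$ with $\chi^n=1$ are the localizations of $N$ at the maximal ideals. In particular, the action on $N$ is trivial exactly when no nontrivial character occurs.

\begin{definition*}
A character $\chi$ of finite order is \emph{local} if there is a valuation ring $\sO\subseteq F$, with residue field $\kappa$, such that $\chi|_{\sO^\times}$ is inflated from a character $\bar\chi$ of $\kappa^\times$ which is trivial or the sign of an ordering of $\kappa$. There is then a largest such ring (see Section~\ref{sec:residue}), and we write $(\kappa_\chi,\bar\chi)$ for its residue field and character.
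\end{definition*}

We allow $\sO=F$, so the trivial character and the signs of orderings are local. So is $a\mapsto\zeta^{v(a)}$, for a discrete valuation $v$ and a root of unity $\zeta$. Our answer is expressed through the groups
\[\sG_n(\kappa,\bar\chi)\coloneqq H_1(\GL_n(\kappa);\St_n^\infty(\kappa)\otimes\bar\chi),\]
where $\St^\infty_n$ is the quotient of $\St^2_n$ by products, and characters are evaluated on determinants. We omit $\bar\chi$ when it is trivial. If $k$ has characteristic zero, $\sG_n(\kappa)$ is the weight $n$ part of the \emph{Goncharov Lie coalgebra} of Kupers, Rudenko, and Sierra, tensored with $k$. It is spanned by multiple polylogarithms \cite{KRS1}, and for a number field it is the weight $n$ part of the Lie coalgebra of mixed Tate motives \cite{KRS2}.

\begin{atheorem}\label{thm:A}
Suppose that $\chi^n=1$, and that $\chi$ is neither trivial nor the sign of an ordering of $F$. Then $H_0(\SL_n(F);\St_n^2(F))_\chi=0$, and:
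\begin{enumerate}[(i)]
\item if $\chi$ is not local, then $H_1(\SL_n(F);\St^2_n(F))_\chi=0$;
\item if $\chi$ is local, then $H_1(\SL_n(F);\St^2_n(F))_\chi\cong\sG_n(\kappa_\chi,\bar\chi)$.
\end{enumerate}
\end{atheorem}

Applying part (i) in all ranks up to $n$ gives our main result.

\begin{atheorem}\label{thm:B}
Every character which occurs in $H_d(\SL_n(F);k)$ for some $d<2n$ is local.
\end{atheorem}

\begin{example*}
The range cannot be enlarged for even $n$. For a real quadratic field $F$, the real cohomology of $\SL_n(F)$ is the continuous cohomology of $\SL_n(\mathbb{R})\times\SL_n(\mathbb{R})$ \cite{BY}. The product of the two Euler classes has degree $2n$, and transforms by the sign of the norm. This character is not local.
\end{example*}

We can also bound the degrees in which a local character occurs, and for characters of order $n$ compute the first group.

\begin{atheorem}\label{thm:C}
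Suppose that $\chi$ has order $m>1$ and is not the sign of an ordering of $F$.
\begin{enumerate}[(i)]
\item We have $H_d(\SL_n(F);k)_\chi=0$ for $d<2n-n/m$.
\item If $m=n$ and $\chi$ is local, then $H_{2n-1}(\SL_n(F);k)_\chi\cong\sG_n(\kappa_\chi,\bar\chi)$.
\end{enumerate}
\end{atheorem}

Thus each weight $n\geq 2$ of the Goncharov Lie coalgebra of $\kappa$ appears in the ordinary homology of $\SL_n(\kappa(t))$. In characteristic zero, $\sG_n(\kappa)$ is nonzero unless $\kappa$ is algebraic over a finite field: iterate the cobracket of \cite[Theorem C.b]{KRS1} on a correlator whose differences are multiplicatively independent. So part (i) is sharp for $m=n$.

\begin{example*}
If $F$ is infinite and not formally real, then $F^\times$ acts trivially on $H_d(\SL_n(F);\Q)$ for $d<3n/2$, so this group injects into $H_d(\GL_n(F);\Q)$. The map $H_{n+1}(\GL_n(F);\Q)\to H_{n+1}(\GL_{n+1}(F);\Q)$ is injective by \cite{GKRW}. Hence so is $H_{n+1}(\SL_n(F);\Q)\to H_{n+1}(\SL_{n+1}(F);\Q)$ for $n\geq3$.
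\end{example*}

When $n$ is an odd prime, these results account for all nontrivial characters in all degrees below $2n$. We record two cases.

\begin{atheorem}\label{thm:D}
Let $n$ be an odd prime and let $K_d$ be the kernel of $H_d(\SL_n(F);k)\to H_d(\GL_n(F);k)$. Then $K_d=0$ for $d<2n-1$. Moreover:
\begin{enumerate}[(i)]
\item If $F$ is the function field of a smooth projective curve $C$ over $\overline{\Q}$ and $k$ has characteristic zero, then $K_{2n-1}\cong\bigoplus_{x\in C(\overline{\Q})}\sG_n(\overline{\Q})^{\oplus(n-1)}$.
\item If $F$ is a global field and $k$ has characteristic $\ell>0$, then $K_{2n-1}\cong\bigoplus_{\mathfrak{p}}k^{\oplus(n-1)}$, where $\mathfrak{p}$ runs over the finite places whose norm has multiplicative order $n$ modulo $\ell$.
\end{enumerate}
\end{atheorem}

Part (ii) is a higher rank counterpart of Hutchinson's computation of $H_3(\SL_2(\Q);\mathbb{Z}[1/2])$ \cite{Hut21}, from which we take the idea of working one character at a time.

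The proof describes a twisted cohomology class as a function on words in the alphabet $F$. This is a twisted form of the correlator presentation in \cite{KRS1}. The new ingredient is a short linear relation which such a function inherits from rank $n+1$ (Proposition~\ref{prop:relation}). The relation is empty for the trivial character. For a nontrivial character, applying it to extremal words forces additive properties of $\ker\chi$, and these produce a place.

\begin{remark*}
We do not treat coefficients of small characteristic. For a local character of order $m<n$ we do not determine the homology in degrees $2n-n/m\le d<2n$, and we do not simplify $\sG_n(\kappa,\bar\chi)$ when $\bar\chi$ is a sign.
\end{remark*}

\section{Twisted correlators}

In this section we reduce Theorem~\ref{thm:A} to a statement about functions on words, and derive the relation that these functions satisfy.

\begin{notation}
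We drop $F$ from $\GL_n(F)$, $\St_n(F)$, and so on. The character $\chi$ satisfies $\chi^n=1$. We put $\chi(0)\coloneqq0$ and $\epsilon\coloneqq\chi(-1)$, so that $\epsilon^n=1$, and call $\chi$ \emph{even} if $\epsilon=1$ and \emph{odd} otherwise.
\end{notation}

The map $\SL_n\times F^\times\to\GL_n$ has finite kernel and abelian cokernel, both of exponent dividing $n$. For a $k[\GL_n]$-module $N$ on which scalars act trivially, it therefore induces an isomorphism
\begin{equation}\label{eq:slgl}
H_*(\SL_n;N)_\chi\otimes H_*(F^\times;k)\cong H_*(\GL_n;N\otimes\chi).
\end{equation}
In a rank $j$ with $\chi^j\neq1$, the center kills the corresponding twisted homology of $\GL_j$.

\subsection{The infinite Steinberg module}
With rational coefficients the results of this subsection are due to \cite{CRR,KRS1}. We include proofs in order to cover positive characteristic.

Let $V$ be an $F$-vector space of finite dimension and $\sL$ a finite set of lines in $V$. The \emph{holonomy Lie algebra} $\fh(\sL)$ over $k$ \cite{Kohno} has generators $X_L$ for $L\in\sL$, and for each plane $P\supset L$ a relation
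\begin{equation}\label{eq:hol}
\Big[X_L,\sum_{L'\in\sL,\,L'\subset P}X_{L'}\Big]=0.
\end{equation}
It is graded by the length of a Lie word and by the span of its letters, and so is its enveloping algebra. A superscript $\tp$ denotes the part of length $\dim V$ and span $V$. For $\sL\subset\sL'$, killing the extra generators gives a surjection $\fh(\sL')\to\fh(\sL)$. We set
\[\St^\infty(V)\coloneqq\colim_{\sL}\,(\fh(\sL)^{\tp})^*,\qquad \St_n^\infty\coloneqq\St^\infty(F^n).\]

Let $\dim V=n$. By \cite[Theorem 1.5]{MPW}, the integral bar complex of the Steinberg algebra on $V$ has homology only in its top degree, where it is $\St^2(V)$. So $\St^2(V)$ is the kernel of the bar differential on the span of the ordered decompositions $[L_1|\cdots|L_n]$ of $V$ into lines. The product of two lines in the Steinberg algebra is their formal difference, so this kernel is the annihilator of the relations \eqref{eq:hol}. That is, $\St^2(V)=\colim\,(U\fh(\sL)^{\tp})^*$. Thus $\St^\infty(V)$ is the quotient by products considered in \cite{CRR,KRS1}. As $n!$ is invertible, the Poincar\'e--Birkhoff--Witt theorem gives an equivariant isomorphism
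\begin{equation}\label{eq:pbw}
\St^2(V)\cong\bigoplus\St^\infty(V_1)\otimes\cdots\otimes\St^\infty(V_r),
\end{equation}
summed over the unordered decompositions $V=V_1\oplus\cdots\oplus V_r$ into nonzero subspaces.

We construct elements using special derivations \cite{Drinfeld,AT}. A tuple $a=(a_0,\ldots,a_n)$ in the free Lie algebra on $Z_0,\ldots,Z_n$ defines a derivation $D_a\colon Z_i\mapsto[Z_i,a_i]$, and such tuples form a Lie algebra under
\[[a,b]_i=D_ab_i-D_ba_i+[a_i,b_i].\]
Let $t_{ij}$ have $i$th entry $Z_j$, $j$th entry $Z_i$, and no other nonzero entries. Then $[t_{ij},t_{il}+t_{jl}]=0$, and $t_{ij}$ commutes with $t_{i'j'}$ if the indices are disjoint. An affine basis $u=(u_0,\ldots,u_n)$ of $V$ therefore gives a homomorphism $\rho_u$ on $\fh(\sL)$ for all large $\sL$, which sends the generator of the line $\langle u_i-u_j\rangle$ to $t_{ij}$ and kills the other generators. A tuple $a$ in its image satisfies $\sum[Z_i,a_i]=0$, so the tensor $\sum Z_ia_i$ is invariant under cyclic rotation.

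\begin{definition}
The \emph{correlator} $C[u]\in\St^\infty(V)$ sends $\lambda$ to the coefficient of $Z_0Z_1\cdots Z_n$ in $\sum_iZ_i\,\rho_u(\lambda)_i$.
\end{definition}

It is $\GL(V)$-equivariant, and is unchanged by translating, scaling, or cyclically rotating $u$. We write $\det u\coloneqq\det(u_1-u_0,\ldots,u_n-u_0)$, and $\hat u_i$ for $u$ with $u_i$ deleted. For an edge $e=\{i<j\}$ of the complete graph on $\{0,\ldots,n\}$ we put $u_e\coloneqq u_j-u_i$. The next lemma holds in every dimension, and we will also use it in dimension $n+1$.

\begin{lemma}\label{lem:cor}
Let $h$ be a nonzero linear functional on $V$.
\begin{enumerate}[(i)]
\item $\St^\infty(V)$ is generated by the $C[0,v_1,\ldots,v_n]$ for bases with all $h(v_i)=1$, subject only to the shuffle relations in $v_1,\ldots,v_n$.
\item There are constants $c_\tau\in k$, indexed by the ordered spanning trees $\tau=(\tau_1,\ldots,\tau_n)$ and independent of $F$, such that with $x=h(u)$ we have
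\[C[u]=\sum_\tau c_\tau\,C[0,u_{\tau_1}/x_{\tau_1},\ldots,u_{\tau_n}/x_{\tau_n}].\]
Terms with some $x_{\tau_i}=0$ are omitted.
\item If $\dim V\geq3$, there is a linear map $\partial\colon\St^\infty(V)\to\bigoplus_{V=H\oplus L}\St^\infty(H)\otimes k\{L\}$, where $L$ is a line, such that with cyclic indices
\[\partial C[u]=\sum_iC[\hat u_i]\otimes\big(\langle u_i-u_{i+1}\rangle-\langle u_i-u_{i-1}\rangle\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $L\not\subset\ker h$ and $L'\subset\ker h$, then \eqref{eq:hol} expresses $[X_L,X_{L'}]$ through lines outside $\ker h$. So the subalgebra generated by those lines is an ideal, and contains $\fh(\sL)^{\tp}$. Hence $\St^\infty(V)$ embeds in the sum, over unordered bases with $h(v_i)=1$, of the duals of the spaces of multilinear Lie words in the $X_{\langle v_i\rangle}$. By induction, a multilinear Lie word $\lambda$ satisfies $\lambda(t_{01},\ldots,t_{0n})_0=\lambda(Z_1,\ldots,Z_n)$. So $C[0,v_1,\ldots,v_n]$ maps to the functional ``coefficient of $X_{\langle v_1\rangle}\cdots X_{\langle v_n\rangle}$''. These functionals span, and the relations among them are the shuffle relations \cite{Ree}. This proves (i).

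For (ii), note that $C[u]$ vanishes on a Lie word unless its letters are the lines $\langle u_e\rangle$ of a spanning tree. On such words its value depends only on the corresponding word in the $t_{ij}$. Write it as a combination $\sum c_\tau$ of coefficient functionals, and restrict to the lines outside $\ker h$.

For (iii), let the $(H,L)$-component of $\partial\xi$ be $\lambda\mapsto\xi([\lambda,X_L])$. If $\lambda$ is a Lie word with $b=\rho_u(\lambda)\neq0$, its letters form a connected graph, because disjoint edges commute. They therefore form a tree on all vertices but one, say $i$. Then $H$ is spanned by the differences in $\hat u_i$, and only the lines $L=\langle u_i-u_j\rangle$ contribute. We have $[b,t_{ij}]_i=[Z_j,b_j]$. The coefficient of $Z_{i+1}\cdots Z_{i-1}$ in this is $C[\hat u_i](\lambda)$ for $j=i+1$, its negative for $j=i-1$, and zero otherwise.
\end{proof}

\subsection{First cohomology as functions on words}
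We regard elements of $F^{n+1}$ as words with letters in $F$.

\begin{definition}
Let $\sZ_n(F,\chi)$ be the space of functions $\phi\colon F^{n+1}\to k$ such that:
\begin{enumerate}[(a)]
\item $\phi$ is invariant under applying an affine transformation of $F$ to all letters, and $\phi(0,\ldots,0)=\phi(0,1,\ldots,1)=0$;
\item for all nonzero functionals $h,h'$ on $F^n$, there is a linear functional $\Phi_{h,h'}$ on $\St^\infty_n$ with
\[\Phi_{h,h'}(C[u])=\chi(\det u)^{-1}\big(\phi(h'(u))-\phi(h(u))\big)\quad\text{for all }u.\]
\end{enumerate}
\end{definition}

Define $s_\tau=\pm1$ by $\det(u_{\tau_1},\ldots,u_{\tau_n})=s_\tau\det u$. Given (a), Lemma~\ref{lem:cor} shows that (b) is equivalent to the following two families of relations, for $0<j<n$ and nonconstant words $x,y$:
\begin{gather}
\sum_{\sigma\in\mathrm{Sh}(j,n-j)}\chi(\mathrm{sgn}\,\sigma)\,\phi(x_0,x_{\sigma(1)},\ldots,x_{\sigma(n)})=0,\label{eq:shuffle}\\
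\phi(y)-\phi(x)=\sum_\tau c_\tau\,\chi(s_\tau x_{\tau_1}\cdots x_{\tau_n})\,\phi(0,y_{\tau_1}/x_{\tau_1},\ldots,y_{\tau_n}/x_{\tau_n}).\label{eq:dec}
\end{gather}

\begin{proposition}\label{prop:cocycles}
Suppose that $(n,\epsilon)\neq(2,-1)$. Then $H_0(\GL_n;\St_n^\infty\otimes\chi)=0$, and the dual of $H_1(\GL_n;\St_n^\infty\otimes\chi)$ is $\sZ_n(F,\chi)$. Every $\phi\in\sZ_n(F,\chi)$ is invariant under cyclic rotation.
\end{proposition}

\begin{proof}
The stabilizer $P_h$ of a nonzero functional acts simply transitively on the bases in Lemma~\ref{lem:cor}~(i). So as a $P_h$-module, $\St_n^\infty\otimes\chi$ is induced from $\mathfrak{S}_n$ and hence projective. Its coinvariants have one generator, which is killed by the signed number of shuffles of each type. For $\epsilon=1$ and type $(1,n-1)$ this number is $n$. For $\epsilon=-1$ and type $(2,n-2)$ it is $n/2$. Thus
\begin{equation}\label{eq:mirabolic}
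H_*(P_h;\St_n^\infty\otimes\chi)=0,
\end{equation}
which gives the first claim.

Let $M=(\St_n^\infty\otimes\chi)^*$. A class in $H^1(\GL_n;M)$ is an equivariant $M$-torsor. By \eqref{eq:mirabolic} it has a unique $P_h$-fixed point $e_h$, and this depends only on the line spanned by $h$. The differences $\Phi_{h,h'}=e_{h'}-e_h$ form an equivariant family with $\Phi_{h,h'}+\Phi_{h',h''}=\Phi_{h,h''}$. Conversely, every such family comes from a unique torsor.

By equivariance, $\Phi(x,y)\coloneqq\chi(\det u)\Phi_{h,h'}(C[u])$ depends only on the words $x=h(u)$ and $y=h'(u)$. It is affine invariant in each, and invariant under simultaneous rotation. Let $\iota_i$ be the word with $0$ in position $i$ and $1$ elsewhere. The $n+1$ numbers $\Phi(\iota_i,\iota_{i+1})$ are equal and have sum zero, so they vanish (compare \cite{Aoki}). Hence $\phi(x)\coloneqq\Phi(\iota_0,x)$, extended by zero on constant words, is rotation invariant. It is the unique element of $\sZ_n(F,\chi)$ giving the family $\Phi_{h,h'}$, and every element of $\sZ_n(F,\chi)$ gives such a family.
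\end{proof}

The excluded case is essentially known from the refined Bloch group, see \cite[Section 2]{Hut21}. Here is a direct argument.

\begin{lemma}\label{lem:ranktwo}
If $\chi$ is odd, quadratic, and not the sign of an ordering, then $H_j(\GL_2;\St_2^\infty\otimes\chi)=0$ for $j\le1$.
\end{lemma}

\begin{proof}
It suffices to treat $\PGL_2$. With $\Lambda^i=\Lambda^ik[\mathbb{P}^1(F)]$ we have $\St_2^\infty=\ker(\Lambda^2\to\Lambda^1)$, which is resolved by $\cdots\to\Lambda^4\to\Lambda^3$. The module $\Lambda^3\otimes\chi$ is projective. Putting $E_i=(\Lambda^i\otimes\chi)_{\PGL_2}$, we must show that $\partial\colon E_4/\partial E_5\to E_3$ is bijective.

The function $o(x,y,z)=\chi(\det(x,y)\det(y,z)\det(z,x))$ identifies $E_3$ with $k$. The generator $[a]=[\infty,0,1,a]$ of $E_4$ has boundary $-(1-\chi(a))(1-\chi(1-a))$. The maps $z\mapsto a/z$ and $z\mapsto(z-a)/(z-1)$ permute its four points evenly, and have determinants $-a$ and $a-1$. So $[a]=0$ whenever $\partial[a]=0$. As $\chi$ is not the sign of an ordering, some $a$ has $\chi(a)=\chi(1-a)=-1$, that is, $\partial[a]\ne0$.

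Let $b$ be another such element. For distinct $x,y\in\{\infty,0,1\}$ we have $o(x,y,a)=o(x,y,b)$ and $o(x,a,b)=o(y,a,b)$. So $[x,y,a,b]$ has zero boundary and vanishes. The boundary of $[\infty,0,1,a,b]$ now gives $[a]=[b]$.
\end{proof}

If $\chi$ is as in Theorem~\ref{thm:A}, we have shown that $H_0(\GL_j;\St_j^\infty\otimes\chi)=0$ for $1\le j\le n$. By Shapiro's lemma and the K\"unneth theorem, the terms of \eqref{eq:pbw} with $r\geq2$ have no twisted homology in degrees $0$ and $1$. With \eqref{eq:slgl} this gives
\begin{equation}\label{eq:reduction}
H_0(\SL_n;\St_n^2)_\chi=0\qquad\text{and}\qquad H_1(\SL_n;\St_n^2)_\chi\cong H_1(\GL_n;\St^\infty_n\otimes\chi).
\end{equation}
An odd quadratic character is local only if it is the sign of an ordering, so Lemma~\ref{lem:ranktwo} settles Theorem~\ref{thm:A} for $(n,\epsilon)=(2,-1)$. We exclude this case until the end of Section~\ref{sec:residue}.

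\subsection{A relation from rank $n+1$}

\begin{proposition}\label{prop:relation}
For $\phi\in\sZ_n(F,\chi)$ and $x\in F^{n+2}$ we have
\begin{equation}\label{eq:R}
\sum_{i\in\mathbb{Z}/(n+2)}\epsilon^i\big(\chi(x_i-x_{i+1})-\chi(x_i-x_{i-1})\big)\phi(\hat x_i)=0.
\end{equation}
\end{proposition}

\begin{proof}
Call the left side $R(x)$. Choose independent functionals $h,h'$ on $V=F^{n+1}$. For a line $L=\langle v\rangle$ outside $\ker h$, put $h_L=h'-(h'(v)/h(v))h$. It kills $L$, so it is nonzero on every complement $H$ of $L$. Define a functional $\Theta$ on the target of $\partial$ by
\[\Theta(C[w]\otimes L)=\frac{\chi(h(v))}{\chi(\det(w_1-w_0,\ldots,w_n-w_0,v))}\big(\phi(h_L(w))-\phi(h(w))\big)\]
if $h$ is nonzero on both $H$ and $L$, and by zero otherwise. It is independent of $v$, and linear by condition (b).

Let $u$ be an affine basis of $V$, and put $x=h(u)$ and $h_i=h_{\langle u_i-u_{i+1}\rangle}$. For $w=\hat u_i$ and $v=u_i-u_{i\pm1}$, the determinant above is $(-1)^{n+1-i}\det u$. Hence
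\[\epsilon\,\chi(\det u)\,\Theta(\partial C[u])=-R(x)+\sum_i\epsilon^i\Big(\chi(x_i-x_{i+1})\phi(h_i(\hat u_i))-\chi(x_i-x_{i-1})\phi(h_{i-1}(\hat u_i))\Big),\]
where terms with a factor $\chi(0)$ are omitted. This remains correct when $\hat x_i$ is constant for some $i$. In that case $x_{i-1}=x_{i+1}$, and both $h_i(\hat u_i)$ and $h_{i-1}(\hat u_i)$ are translates of $h'(\hat u_i)$, so the $i$th summand is zero.

Since $h_i(u_i)=h_i(u_{i+1})$, the words $h_i(\hat u_i)$ and $h_i(\hat u_{i+1})$ agree up to rotation. So the sum telescopes to zero, and $R(h(u))=-\epsilon\chi(\det u)\Theta(\partial C[u])$. Now $R(0,1,\ldots,1)=0$ by (a). Thus $\Theta\circ\partial$ vanishes on the generators of Lemma~\ref{lem:cor}~(i), and is zero. Every nonconstant word is of the form $h(u)$, and $R$ vanishes on constant words.
\end{proof}

We will use \eqref{eq:R} in the following form as well. Extend $\phi$ multilinearly to the vector space with basis $\{[s]\mid s\in F\}$, and define the \emph{contraction} of two letters by
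\[[s]*[t]\coloneqq\chi(s-t)([t]-[s]),\qquad\text{so that}\qquad[t]*[s]=-\epsilon\,[s]*[t].\]
Then \eqref{eq:R} is the multilinear identity
\begin{equation}\label{eq:contract}
\sum_{i\in\mathbb{Z}/(n+2)}\epsilon^i\,\phi(\ldots,x_i*x_{i+1},\ldots)=0,
\end{equation}
in which words are read cyclically.

\section{Theorem A (i): constructing a place}\label{sec:place}

Let $\chi\ne1$ and $0\neq\phi\in\sZ_n(F,\chi)$. We will prove that $\chi$ is local. By \eqref{eq:reduction} and Proposition~\ref{prop:cocycles}, this gives Theorem~\ref{thm:A}~(i).

\begin{notation}
Put $\chi'\coloneqq\chi$ if $\chi$ is even and $\chi'\coloneqq\chi^2$ if $\chi$ is odd. A word $x$ is \emph{essential} if $\phi(x)\neq0$. A \emph{minimal alphabet} is a subset of $F$ of least possible size containing the letters of an essential word. Using affine invariance, we always assume that it contains $0$ and $1$.
\end{notation}

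An essential word in a minimal alphabet uses all of its letters. By (a) and rotation, no letter occurs more than $n-1$ times in an essential word.

\subsection{Extremal words}

\begin{lemma}\label{lem:mono}
If $S$ is a minimal alphabet, then $\chi'(s-t)=1$ for all distinct $s,t\in S$.
\end{lemma}

\begin{proof}
It suffices to show that for each $p\in S$, the value $\chi'(p-t)$ is independent of $t\in S\setminus p$. Suppose not. Let $d$ be the largest multiplicity of $p$ in an essential word in $S$. An essential word with this multiplicity can be rotated to the form $x=t\,p^j\,t'w$, with $j\geq0$, $t,t'\neq p$, and $\chi'(p-t)\neq\chi'(p-t')$. Among all such words choose one with $j$ maximal.

Apply \eqref{eq:contract} to $t\,p^{j+1}t'w$. Every resulting word arises by deleting a letter. Deleting a letter other than $p$ gives an inessential word, by maximality of $d$. Deleting a $p$ outside the displayed block does too, by maximality of $j$. Since $[p]*[p]=0$, what remains is
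\[\big({-\epsilon}\chi(p-t)+\epsilon^{j+1}\chi(p-t')\big)\phi(x)=0.\]
Both factors are nonzero, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $S=B\sqcup B'\subset F$ be finite. Assume that for $b\in B$ and $t\in B'$ the value $\chi(b-t)$ is independent of $b$, and that $\chi'(b-t)=1$. Let $q\neq q'$ be elements of $B$ with $\chi(s-q)=\chi(s-q')$ for all $s\in S\setminus\{q,q'\}$. Assume finally that $\chi'(p-q')\neq1$ for some $p\in B\setminus q'$.

Then on words in $S$ which have a letter in $B'$, replacing occurrences of $q'$ by $q$ does not change $\phi$.
\end{lemma}

\begin{proof}
Change basis by replacing the letter $[q']$ with $\delta=[q']-[q]$. We have $[s]*\delta=\chi(s-q')\delta$ for $s\in S\setminus q'$, and $\delta*\delta\in k\delta$. Call a word in the new letters \emph{mixed} if it contains $\delta$ and a letter of $B'$. We must show that $\phi$ vanishes on mixed words.

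If it does not, repeat the proof of Lemma~\ref{lem:mono} among the essential mixed words, reading $\chi(p-\delta)$ as $\chi(p-q')$. A block $t\,p^j\,t'$ of the required kind exists, because $\chi'(p-q')\neq1$ while $\chi'(p-t)=1$ for $t\in B'$. Every word produced by a contraction still contains $\delta$. It is therefore mixed, unless we have deleted the only letter $t$ from $B'$. In that case both neighbors of $t$ lie in $B\cup\{\delta\}$. If $t$ has position $i$, the coefficient of this deletion is
\[-\epsilon^{i-1}\chi(q-t)+\epsilon^i\chi(t-q)=0.\]
So we reach the same contradiction.
\end{proof}

For the remaining arguments we use the free algebra $A_S=k\langle X_s\mid s\in S\rangle$ on a finite set $S\subset F$. Its generators are primitive and have the parity of $\chi$, and brackets and derivations follow the Koszul sign rule. For any $z\in F$ define
\[\Psi_z\coloneqq\sum_{x\in S^n}\phi(z,x_1,\ldots,x_n)X_{x_1}\cdots X_{x_n},\qquad Y_z\coloneqq\sum_{s\in S}\chi(z-s)X_s.\]
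The element $\Psi_z$ is even, and it is primitive by \eqref{eq:shuffle}. Define derivations of $A_S$ by
\[DX_s\coloneqq[\Psi_s,X_s],\qquad TX_s\coloneqq[Y_s,X_s],\qquad T_z\coloneqq T-\ad Y_z.\]
By rotation invariance, for scalars $y_s$ we have
\begin{equation}\label{eq:D}
D\Big(\sum_sy_sX_s\Big)=\sum_{x\in S^{n+1}}(y_{x_n}-y_{x_0})\,\phi(x)\,X_{x_0}\cdots X_{x_n}.
\end{equation}
In particular $D$ kills $\Sigma\coloneqq\sum_sX_s$. The coefficient of $X_{x_1}\cdots X_{x_{n+1}}$ in $T_z\Psi_z$ is the sum of the terms $i\neq0$ of \eqref{eq:R} for the word $(z,x_1,\ldots,x_{n+1})$. By \eqref{eq:D}, its coefficient in $-DY_z$ is the term $i=0$. Hence
\begin{equation}\label{eq:Rfree}
DY_z=T_z\Psi_z\qquad\text{for all }z\in F.
\end{equation}

\begin{lemma}\label{lem:rot}
Let $e_1,\ldots,e_r$ be independent vectors in a vector space $E$, and let $g_i\in E^{\otimes j}$ satisfy $\sum e_ig_i=\pm\sum g_ie_i$. Then cyclic rotation multiplies $\sum e_ig_i$ by the same sign, and each $g_i$ lies in the subalgebra generated by $e_1,\ldots,e_r$.
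\end{lemma}

\begin{proof}
Rotation sends $\sum e_ig_i$ to $\sum g_ie_i$. Since the first factor of this tensor lies in the span of the $e_i$, so does every factor.
\end{proof}

We apply this with $E$ the part of $A_S$ of degree $1$ or $2$. Let $e\neq0$ be an even primitive element, of degree $1$ if $\chi$ is even and of degree $2$ if $\chi$ is odd. An element of degree $n$ commuting with $e$ is then a multiple of a power $e^j$ with $2\le j\le n$, and this power is not primitive. So
\begin{equation}\label{eq:centralizer}
\text{no nonzero primitive element of degree $n$ commutes with $e$.}
\end{equation}
When a letter $p$ has been chosen, we write $X=X_p$, and $f^{(j)}$ for the component of $f\in A_S$ of degree $j$ in $X$.

\subsection{Even characters}
In this subsection $\epsilon=1$.

\begin{lemma}\label{lem:external}
Let $S\subset F$ be finite and let $p\in S$ satisfy $\chi(p-t)=1$ for all $t\in S\setminus p$. Let $x$ be an essential word in $S$ in which $p$ has the largest possible multiplicity $d$. If $z\notin S$ and $\chi(z-p)\neq1$, then $\Psi_z$ has degree less than $d$ in $X$, and $\chi(z-t)$ is the same for all letters $t\neq p$ of $x$.
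\end{lemma}

\begin{proof}
The derivation $T_z$ raises the degree in $X$ by at most one, and the part which raises it is $(1-\chi(z-p))\ad X$. By \eqref{eq:D}, $DY_z$ has degree at most $d$ in $X$. The first claim follows from \eqref{eq:Rfree} and \eqref{eq:centralizer}. The component of degree $d$ of \eqref{eq:Rfree} then has the form
\[\sum_{t\neq p}\chi(z-t)[\Psi_t^{(d)},X_t]+[g,X]=0\]
for some $g$. By Lemma~\ref{lem:rot}, the tensor $\sum_{t\neq p}\chi(z-t)X_t\Psi_t^{(d)}+Xg$ is rotation invariant. Its coefficient on a rotation of $x$ beginning with $t\neq p$ is $\chi(z-t)\phi(x)$.
\end{proof}

\begin{proposition}\label{prop:rigid}
The set $\fn\coloneqq\{z\in F\mid\chi(z)\neq1,\ \chi(1-z)=1\}$ has the following properties.
\begin{enumerate}[(1)]
\item If $z\in F^\times$ and $\chi(z)\neq1$, then exactly one of $z$ and $z^{-1}$ lies in $\fn$.
\item If $z,w\in\fn$, then $\chi(1-z-w)=1$.
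\end{enumerate}
\end{proposition}

\begin{proof}
Let $S$ be a minimal alphabet. For (1), let $z\neq0,1$ satisfy $\chi(z)\neq1$ and $\chi(z-1)\neq1$. We must show that $\chi(z)=\chi(z-1)$. Note that $z\notin S$ by Lemma~\ref{lem:mono}. If $S$ has a third element $t$, then Lemma~\ref{lem:external} for $p=1$ and $p=0$ gives $\chi(z)=\chi(z-t)=\chi(z-1)$.

So let $S=\{0,1\}$ and $p=0$. Suppose that the nonzero numbers $\alpha=\chi(z)-1$ and $\beta=\chi(z-1)-1$ differ. Here $T=\ad\Sigma$, and \eqref{eq:Rfree} reads
\[(\alpha-\beta)[\Psi_0,X_0]=\alpha[\Psi_z,X_0]+\beta[\Psi_z,X_1].\]
With $d$ as in Lemma~\ref{lem:external}, put $b=\Psi_0^{(d-1)}\neq0$. The component of degree $d$ gives $\alpha\Psi_z^{(d-1)}=(\alpha-\beta)b$. The component of degree $d-1$ then gives $[b,X_1]+[g,X_0]=0$ for some $g$, so $X_1b+X_0g$ is rotation invariant. Together with the rotation invariance of $\phi$, this shows that the coefficients of $b$ satisfy
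\[b(w\,s\,w')=b(w'\,s\,w)\]
for both letters $s$ and all words $w,w'$. Taking $w$ empty shows that $b$ is rotation invariant, and then $b(w\,s\,w')=b(s\,w\,w')$. So $b$ is a symmetric tensor. The shuffle relation of type $(1,n-1)$ now gives $nb=0$, a contradiction.

For (2), we may assume $z,w\neq0$. Lemma~\ref{lem:external} for $p=0$ gives $\chi(z-t)=\chi(z-1)=1$ for all $t\in S\setminus0$. So Lemma~\ref{lem:merge} applies to $S\cup z$, with $B=\{0,z\}$, $p=q=0$ and $q'=z$. It says that the letters $0$ and $z$ are interchangeable in any word in $S\cup z$ containing $1$.

Choose an essential word $x$ in $S$ in which $1$ has maximal multiplicity. This multiplicity is then also maximal for $S\cup z$. Replacing one $0$ in $x$ by $z$ gives an essential word $x'$, which still has a letter $t\in S\setminus1$. Apply Lemma~\ref{lem:external} to $S\cup z$, with $p=1$ and the external point $1-w$. The words $x'$ and $x$ give
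\[\chi(1-w-z)=\chi(1-w-t)=\chi(1-w)=1.\qedhere\]
\end{proof}

The next lemma completes the even case. It is an instance of the construction of valuations from rigid elements, due to Ware and Arason--Elman--Jacob \cite{Ware,AEJ}.

\begin{lemma}\label{lem:valuation}
An even character $\chi\neq1$ satisfies (1) and (2) if and only if it is trivial on the units of a valuation ring. The largest such ring is then
\[\sO=\{x\in F\mid\chi(1-xz)=1\text{ for all }z\in\fn\}.\]
If $u$ lies in its maximal ideal $\fm$ and $\chi(u)=1$, there is a nonzero $z\in\fm$ with $\chi(z)\neq1$ and $u/z\in\fm$.
\end{lemma}

\begin{proof}
Put $U=\ker\chi$. If $\chi$ is trivial on the units of a valuation ring $\sO'$ with maximal ideal $\fm'$, then $\fn=\fm'\setminus U$. So (1) and (2) hold, and $\sO'\subseteq\sO$.

Now assume (1) and (2). The set $\fn$ is stable under $z\mapsto z/(z-1)$, so the identity
\[1-xy=(1-x)(1-y)\Big(1-\frac{x}{x-1}-\frac{y}{y-1}\Big)\]
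and (2) show that $\fn\subseteq\sO$. Taking $x=y$ shows that $-\fn=\fn$. By (1) we get $\sO\setminus U=\fn$. An element $u\in U$ lies in $\sO$ exactly when $u\fn\subseteq\fn$, so $(\sO\cap U)\sO\subseteq\sO$, and $\pm1\in\sO$. The identity $1-(1+x)z=(1-z)(1-x\frac{z}{1-z})$ shows that $1+\sO\subseteq\sO$. In particular $1+\fn\subseteq\sO\cap U$. For $x,y\in\fn$ we deduce that
\[1-xy=(1-y)\Big(1+(1-x)\frac{y}{1-y}\Big)\in\sO,\]
so $xy\in\sO$. Hence $\sO$ is closed under multiplication.

If $u\in U$ and $u^{-1}\notin\sO$, there is a nonzero $z\in\fn$ with $z/u\notin\fn$. Then $u/z\in\fn$ by (1), and $u=z\cdot(u/z)\in\sO$. So every element of $F^\times$ or its inverse lies in $\sO$. With $1+\sO\subseteq\sO$, this makes $\sO$ a valuation ring. Its units lie in $U$ by (1), so $\fn\subseteq\fm$. The element $z$ just found proves the last claim.
\end{proof}

\subsection{Odd characters}
In this subsection $\epsilon=-1$, so $n\geq4$ is even. A character of finite order whose kernel is closed under addition is local, with ordered residue field. This is Becker's theorem on orderings of higher level, see \cite[Section 2]{BHR}. So it suffices to prove that $\ker\chi$ is closed under addition.

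We work with the square of the odd derivation $T_z$. Put $a_{st}=\chi(s-t)$, and in any $A_S$ define
\[Q_z\coloneqq TY_z-Y_z^2+\Sigma^2=\sum_{s,t\in S}c(z,s,t)X_sX_t,\qquad c(z,s,t)=1+a_{zs}a_{st}+a_{st}a_{tz}+a_{tz}a_{zs}.\]
The function $c$ is symmetric, and direct calculation gives $T_z^2X_s=[Q_s-Q_z,X_s]$. By \eqref{eq:Rfree} we have $[D,T]X_s=[DY_s-T_s\Psi_s,X_s]=0$. Therefore $DQ_z=T_zDY_z=T_z^2\Psi_z$. Writing $\Delta$ for the derivation $X_s\mapsto[Q_s,X_s]$, we obtain
\begin{equation}\label{eq:square}
DQ_z=\Delta\Psi_z-[Q_z,\Psi_z].
\end{equation}

Let $S$ be a minimal alphabet. By Lemma~\ref{lem:mono}, $a_{st}=\pm1$ for distinct $s,t\in S$. Call a triple of distinct letters \emph{cyclic} if $a_{zs}=a_{st}=a_{tz}$. On $S$, the function $c$ is $4$ on cyclic triples, $1$ on constant triples, and $0$ otherwise.

\begin{lemma}\label{lem:acyclic}
A minimal alphabet contains no cyclic triple. Hence $\Delta=0$ on $A_S$.
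\end{lemma}

\begin{proof}
Suppose $\{z,p,q\}\subseteq S$ is cyclic, and work in $A_{S\setminus z}$. There $D=0$ by minimality. We claim that $\Psi_z\neq0$. Let $y$ be an essential word in $S$. Let $x$ have the letter $1$ where $y$ has the letter $z$, and $0$ elsewhere. Then $\phi(x)=0$, because $|S|\geq3$. Each word on the right of \eqref{eq:dec} has the form $(0,z-s_1,\ldots,z-s_n)$ with $s_i\in S\setminus z$, and is affinely equivalent to $(z,s_1,\ldots,s_n)$. This proves the claim.

Grade $A_{S\setminus z}$ by the total degree in $X_p$ and $X_q$. Let $\Psi$ be the top component of $\Psi_z$, and put $Z=[X_p,X_q]$. By \eqref{eq:square}, $\Psi$ is killed by the part of $\Delta-\ad Q_z$ which raises this degree by two. That part is $\Delta'-4\ad Z$, where $\Delta'$ kills $X_p$ and $X_q$, and $\Delta'X_s=c(s,p,q)[Z,X_s]$ for the other letters. If $|S|=3$, this contradicts \eqref{eq:centralizer}.

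Otherwise, choose letters $s_1,\ldots,s_r\notin\{p,q\}$ such that $\Psi$ has a nonzero component in the span of the elements $w_0X_{s_1}w_1\cdots X_{s_r}w_r$ with $w_j\in k\langle X_p,X_q\rangle$. Every letter of $S\setminus\{z,p,q\}$ is among the $s_j$. On this span our operator is $\sum_j\theta_j$, where $\theta_j$ acts on $w_j$ by
\[w_j\longmapsto c_{j+1}w_jZ-c_jZw_j,\qquad c_0=c_{r+1}=4,\quad c_j=c(s_j,p,q)\in\{0,4\}\text{ otherwise}.\]
If some $c_j$ is zero, then some $\theta_j$ is multiplication by $\pm4Z$ on one side, and is injective. Looking at the terms of highest degree in $w_j$ shows that the sum is then injective, which is impossible. So $\{s,p,q\}$ is cyclic for any fourth letter $s$, and by symmetry so is $\{s,q,z\}$. This gives $a_{qs}=a_{pq}=a_{qz}=a_{sq}$, contradicting $\epsilon=-1$.

It follows that $Q_s=X_s^2$ in $A_S$ for all $s\in S$, so $\Delta=0$.
\end{proof}

\begin{proposition}
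The kernel of $\chi$ is closed under addition.
\end{proposition}

\begin{proof}
If not, there is an element $a$ with $\chi(a)=1$ and $\chi(1+a)\neq1$. Take $p=1$ and $z=1+a$. Then $c(z,1,1)=0$ and $c(z,1,0)=2-2\chi(z)\neq0$. So $Q_z$ is the sum of $[X,W]$ and terms not involving $X$, where
\[W=\sum_{t\neq1}c(z,1,t)X_t\]
has nonzero coefficient on $X_0$. Let $d$ be the largest multiplicity of $1$ in an essential word in $S$, and put $G=(DW)^{(d)}$. A word attaining this multiplicity contains both $0$ and $1$, so it has two cyclically adjacent letters whose coefficients in $W$ differ. By \eqref{eq:D}, $G\neq0$.

By Lemma~\ref{lem:acyclic}, equation \eqref{eq:square} reads $DQ_z=[\Psi_z,Q_z]$. The left side has degree at most $d+1$ in $X$, so $\Psi_z$ has degree at most $d$ by \eqref{eq:centralizer}. With $\Psi=\Psi_z^{(d)}$, the component of degree $d+1$ is
\begin{equation}\label{eq:top}
[X,G]=[\Psi,[X,W]],\qquad\text{that is,}\qquad[X,G-[\Psi,W]]=[W,[\Psi,X]].
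\end{equation}
By Lemma~\ref{lem:rot}, both $[\Psi,X]$ and $G-[\Psi,W]$ lie in $k\langle X,W\rangle$. Extend $X,W$ to a basis of the generators. The part of $\Psi$ involving the other basis vectors commutes with $X$, so it is zero. Hence $\Psi$ and $G$ lie in $k\langle X,W\rangle$.

Suppose that $|S|\geq3$. Killing all generators except $X_0$ and $X_1$ is injective on $k\langle X,W\rangle$. It kills $G$, since every monomial of $G$ contains every letter. This is a contradiction.

Suppose that $S=\{0,1\}$, and put $b=\Psi_1^{(d-1)}$. Since $DX_0=-DX=[X,\Psi_1]$, equation \eqref{eq:top} becomes $[X^2,b]=[\Psi,[X,X_0]]$. By Lemma~\ref{lem:rot}, $b$ lies in the subalgebra generated by $X^2$ and $XX_0+X_0X$. This has the following meaning for a word $x$ with $x_0=1$ in which $1$ has multiplicity $d$. The value $\phi(x)$ is unchanged by swapping $x_{2j-1}$ and $x_{2j}$, and it vanishes if both are $0$. In particular, the number $n+1-d$ of zeros is at most $n/2$.

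Now take any word with multiplicity $d$, and two cyclically adjacent positions $i,i+1$ of which at least one carries a $0$. One of the $n/2$ positions $i+2,i+4,\ldots,i+n$ must carry a $1$. Rotating it to the front moves $i,i+1$ to positions $2j-1,2j$. So adjacent letters can always be swapped, and $\phi$ vanishes when two zeros are adjacent. An essential word has at least two zeros, so this is again a contradiction.
\end{proof}

This completes the proof of Theorem~\ref{thm:A}~(i).

\section{Theorem A (ii): the residue field}\label{sec:residue}

Let $\chi$ be local, with respect to a valuation ring $\sO'$. If $\chi$ is odd then its kernel is closed under addition, as one sees by writing $a+b=a(1+b/a)$ with $b/a\in\sO'$. So if $\chi'=1$, then $\chi$ is trivial or the sign of an ordering, and the largest ring for $\chi$ is $F$.

Assume that $\chi'\neq1$. Let $\sO\supseteq\sO'$ be the ring which Lemma~\ref{lem:valuation} attaches to $\chi'$, with maximal ideal $\fm$, residue field $\kappa$, and valuation $v$. As $\fm$ is contained in the maximal ideal of $\sO'$, we have $\chi(1+\fm)=1$. The induced character $\bar\chi$ is trivial if $\chi$ is even. If $\chi$ is odd, then $\bar\chi$ is quadratic with additively closed kernel, so it is the sign of an ordering. Thus $\sO$ is the largest ring for $\chi$, and $\kappa=\kappa_\chi$.

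\begin{lemma}\label{lem:reduction}
Let $\phi\in\sZ_n(F,\chi)$. If $x\in\sO^{n+1}$ has nonconstant reduction, then $\phi(x)$ depends only on this reduction.
\end{lemma}

\begin{proof}
Let $x$ and $y$ have the same nonconstant reduction. We induct on the size of the set $S$ of their letters. If $S$ injects into $\kappa$, then $x=y$. Otherwise choose $q\neq q'$ in $S$ with $v(q-q')$ maximal, so that $q-q'\in\fm$.

For all other $s\in S$, the quotient $(s-q)/(s-q')$ is a unit. We may arrange that $\chi$ is trivial on these units. This is automatic if $\chi$ is even. If $\chi$ is odd, consider the $s\in S$ for which $(s-q)/(q'-q)$ lies in $\sO$. These quotients have distinct residues, and we replace $q,q'$ by two such elements whose residues are consecutive in the ordering of $\kappa$.

If $\chi'(q'-q)\neq1$, put $p=q$. Otherwise Lemma~\ref{lem:valuation} gives a nonzero $z\in\fm$ with $\chi'(z)\neq1$ and $(q'-q)/z\in\fm$, and we put $p=q+z$. In either case Lemma~\ref{lem:merge} applies to $S\cup p$, with $B$ the set of its elements congruent to $q$. So we may replace $q'$ by $q$ throughout $x$ and $y$, which makes $S$ smaller.
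\end{proof}

By a \emph{lattice} $\Lambda\subset V=F^n$ we mean the $\sO$-span of a basis. Each line $L\subset V$ reduces to a line $\bar L\subset\bar\Lambda=\Lambda/\fm\Lambda$. Sending $X_{\bar L}$ to the sum of the $X_L$ above it defines a homomorphism $\fh(\bar\sL)\to\fh(\sL)$. Indeed, the relation \eqref{eq:hol} for $\bar L\subset\bar P$ maps to the sum of the relations for the pairs $L\subset P$ above it, because brackets of lines with equal reduction cancel. Dualizing gives a map
\[\mathrm{sp}_\Lambda\colon\St^\infty(V)\longrightarrow\St^\infty(\bar\Lambda).\]

\begin{lemma}\label{lem:sp}
Let $\Lambda_u$ be the lattice spanned by the $u_i-u_0$, and let $\bar u$ be the reduction of $u-u_0$ in $\bar\Lambda_u$. Then $\mathrm{sp}_{\Lambda_u}C[u]=C[\bar u]$, and $\mathrm{sp}_\Lambda C[u]=0$ if $\Lambda$ is not homothetic to $\Lambda_u$.
\end{lemma}

\begin{proof}
Let $\sL$ be the set of lines $\langle u_i-u_j\rangle$. The first claim is immediate from the definition. If $\mathrm{sp}_\Lambda C[u]\neq0$, then $\fh(\bar\sL)^{\tp}\neq0$, so $\bar\sL$ spans $\bar\Lambda$. Hence there are a spanning tree $\tau$, scalars $\gamma_i$, and a basis $f_i$ of $\Lambda$ such that $u_{\tau_i}=\gamma_if_i$.

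Every $u_i-u_j$ is a signed sum of some of the $\gamma_lf_l$. So each line of $\bar\sL$ lies in one of the summands of $\bar\Lambda$ obtained by grouping the $\bar f_l$ according to the value of $v(\gamma_l)$. Generators from different summands commute by \eqref{eq:hol}. Since $\fh(\bar\sL)^{\tp}\neq0$, there is only one summand. Thus $\Lambda_u=\gamma_1\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}~(ii)]
Correlators span $\St^\infty(V)$, so by Lemma~\ref{lem:sp} the maps $\mathrm{sp}_\Lambda$ assemble to an equivariant map
\[\St^\infty_n(F)\longrightarrow\bigoplus_{[\Lambda]}\St^\infty(\bar\Lambda)=\mathrm{Ind}_{F^\times\GL_n(\sO)}^{\GL_n(F)}\St^\infty_n(\kappa),\]
where the sum is over homothety classes. Shapiro's lemma and reduction modulo $\fm$ give a map
\[\mathrm{sp}\colon H_1(\PGL_n(F);\St_n^\infty(F)\otimes\chi)\longrightarrow H_1(\PGL_n(\kappa);\St_n^\infty(\kappa)\otimes\bar\chi).\]
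On both sides we may replace $\PGL_n$ by $\GL_n$, because the coinvariants vanish by Proposition~\ref{prop:cocycles}. By \eqref{eq:reduction}, it remains to show that the dual of $\mathrm{sp}$ is bijective.

Let $\bar\phi\in\sZ_n(\kappa,\bar\chi)$ correspond to a torsor with fixed points $e_{\bar h}$. Its pullback along $\mathrm{sp}$ is obtained from the product, over all $[\Lambda]$, of the translates of this torsor. In this product the point $(e_{\bar h_\Lambda})_{[\Lambda]}$ is fixed by $P_h$, where $\bar h_\Lambda$ is the reduction of a multiple of $h$ mapping $\Lambda$ onto $\sO$. So the pullback is given by the family
\[\Phi_{h,h'}=\sum_{[\Lambda]}\chi(\det g_\Lambda)^{-1}\,\bar\Phi_{\bar h_\Lambda,\bar h'_\Lambda}\circ\mathrm{sp}_\Lambda,\]
where $\Lambda=g_\Lambda\sO^n$, and $g_\Lambda$ is used to identify $\bar\Lambda$ with $\kappa^n$. On $C[u]$ only $\Lambda_u$ contributes. It follows that the dual of $\mathrm{sp}$ sends $\bar\phi$ to the function $\phi$ with
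\[\phi(x)=\bar\phi(\bar x)\qquad\text{for all $x\in\sO^{n+1}$ with nonconstant reduction $\bar x$}.\]
This determines $\phi$, as every nonconstant word is affinely equivalent to such an $x$. The dual is visibly injective.

Conversely, let $\phi\in\sZ_n(F,\chi)$. By Lemma~\ref{lem:reduction} the same formula defines a function $\bar\phi$, which we extend by zero on constant words. It satisfies (a) and \eqref{eq:shuffle}. To check \eqref{eq:dec} for $\bar x$ and $\bar y$, lift both words along a set-theoretic section $\kappa\to\sO$. Then each $x_{\tau_i}$ is zero or a unit. Each word on the right of \eqref{eq:dec} has letters in $\sO$ and nonconstant reduction, because $\tau$ is a spanning tree and $\bar y$ is nonconstant. So the relation for $x,y$ is term by term the relation for $\bar x,\bar y$. Hence $\bar\phi\in\sZ_n(\kappa,\bar\chi)$, and the dual is surjective.
\end{proof}

\section{Theorems B and C: homology of special linear groups}

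That a vanishing line for double Steinberg homology implies one for ordinary homology is the principle behind \cite{GKRW} and \cite[Theorem D]{ACKSS}. We prove the twisted version that we need directly.\footnote{In particular we do not use \cite[Lemma 5.1]{ACKSS}. It cannot hold as stated for $q=1$, where it concerns the inclusion of the trivial group into $F^p$.}

\begin{lemma}\label{lem:parabolic}
Let $P\subset\GL_j$ be the standard parabolic subgroup with block sizes $j_1,\ldots,j_r$. For $i=0,1$ we have
\[H_*(P;\St_j^{\otimes i}\otimes\chi)\cong\bigotimes_{l=1}^rH_*(\GL_{j_l};\St_{j_l}^{\otimes i}\otimes\chi).\]
\end{lemma}

\begin{proof}
Write $P=M\ltimes N$ with $M=\prod\GL_{j_l}$. For $i=1$, use that the restriction of $\St_j$ to $P$ is induced from the $M$-module $\bigotimes\St_{j_l}$ \cite[Section 1]{Reeder}.

Let $i=0$. The group $N$ is a finite iterated extension of $F$-vector spaces, so it is $k$-acyclic if $F$ and $k$ have different characteristics. Otherwise both have characteristic zero. Let $g$ be the central element of $M$ which is the scalar $2^{-nl}$ on the $l$th block, so that $\chi(\det g)=1$. It acts on each block of $N$ by an integer greater than $1$. So for $q>0$, the group $H_q(N;k)$ has a finite filtration on whose quotients $g$ acts by integers greater than $1$. Then $g-1$ is invertible on $H_q(N;k)\otimes\chi$, and the $M$-homology of this module vanishes.
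\end{proof}

For $i=0,1,2$ put
\[\sH^i_{j,d}\coloneqq H_{d-i(j-1)}(\GL_j;\St_j^{\otimes i}\otimes\chi).\]
The augmented chain complex of the Tits building is an exact sequence
\begin{equation}\label{eq:tits}
0\longrightarrow\St_j\longrightarrow C_{j-1}\longrightarrow\cdots\longrightarrow C_0=k\longrightarrow0,
\end{equation}
where $C_{r-1}$ is the sum of the $k[\GL_j/P]$ over the standard parabolic subgroups with $r$ blocks. Tensor it with $\St_j^{\otimes i}\otimes\chi$, for $i=0$ or $1$. By Lemma~\ref{lem:parabolic} we obtain a spectral sequence converging to $\sH^{i+1}_{j,*}$, with first page the sum of the groups
\begin{equation}\label{eq:ss}
\sH^i_{j_1,d_1}\otimes\cdots\otimes\sH^i_{j_r,d_r},\qquad j_1+\cdots+j_r=j,\quad j_l\geq1.
\end{equation}
Such a group lies in column $r-1$ and total degree $d_1+\cdots+d_r+(i+1)(r-1)$.

\begin{lemma}\label{lem:line}
Let $\lambda$ be a real number. If $\sH^2_{j,d}=0$ whenever $1\le j\le n$ and $d<\lambda j$, then the same holds for $\sH^0_{j,d}$.
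\end{lemma}

\begin{proof}
We pass from $\sH^{i+1}$ to $\sH^i$ by induction on $j$. The groups \eqref{eq:ss} with $r\geq2$ vanish in total degrees less than $\lambda j+1$. So for $d<\lambda j$, no differential reaches the group $\sH^i_{j,d}$ in column zero, and it injects into $\sH^{i+1}_{j,d}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\chi^n=1$ with $\chi$ not local, and let $1\le j\le n$. If $\chi^j\neq1$, then $\sH^2_{j,*}=0$. If $\chi^j=1$, then Theorem~\ref{thm:A} in rank $j$ and \eqref{eq:slgl} give $\sH^2_{j,d}=0$ for $d<2j$. By Lemma~\ref{lem:line}, $H_d(\GL_n;\chi)=0$ for $d<2n$. Now apply \eqref{eq:slgl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We may assume that $m$ divides $n$. By Theorem~\ref{thm:A} and \eqref{eq:slgl}, for $j\le n$ the group $\sH^2_{j,d}$ vanishes unless $m$ divides $j$ and $d\geq2j-1$. In that case $d\geq(2-1/m)j$. Part (i) follows from Lemma~\ref{lem:line} and \eqref{eq:slgl}.

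If $m=n$, then $\sH^i_{j,*}=0$ for $0<j<n$. Both spectral sequences in rank $n$ are then concentrated in column zero, so
\[H_d(\GL_n;\chi)\cong H_{d-2n+2}(\GL_n;\St_n^2\otimes\chi)\qquad\text{for all }d.\]
These groups vanish for $d<2n-1$. So for $d=2n-1$, \eqref{eq:slgl} identifies the two sides with $H_{2n-1}(\SL_n;k)_\chi$ and $H_1(\SL_n;\St^2_n)_\chi$. Theorem~\ref{thm:A}~(ii) finishes the proof.
\end{proof}

\section{Theorem D: curves and global fields}

Let $n$ be an odd prime. We first compute the contribution of a finite residue field.

\begin{lemma}\label{lem:finite}
If $k$ has characteristic $\ell>n+1$, then $\sG_n(\F_q)\cong k$ when $q$ has order $n$ modulo $\ell$, and $\sG_n(\F_q)=0$ otherwise.
\end{lemma}

\begin{proof}
Let $G=\GL_n(\F_q)$. If $q$ does not have order $n$, then $\ell$ does not divide the index $(q^n-1)/(q-1)$ of $\F_q^\times\times P_h$ in $G$. The claim follows from \eqref{eq:mirabolic} by transfer.

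If $q$ has order $n$, all proper parabolic subgroups have order prime to $\ell$. So the modules $C_1,\ldots,C_{n-1}$ in \eqref{eq:tits} and the terms with $r\geq2$ in \eqref{eq:pbw} are projective. Shifting dimensions twice gives
\[\sG_n(\F_q)\cong H_1(G;\St_n^2)\cong H_{2n-1}(G;k).\]
By Quillen's computation \cite{Quillen}, $H^*(G;k)$ is free graded-commutative on two classes, of degrees $2n-1$ and $2n$. So this group is $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Put $N=H_d(\SL_n;k)$. By \eqref{eq:slgl}, $K_d$ is the kernel of $N\to N_{F^\times}$. It is therefore spanned by the elements $a\cdot x-x$, its coinvariants vanish, and $(K_d)_\chi=N_\chi$ for $\chi\neq1$. Every nontrivial character with $\chi^n=1$ has order $n$ and is even. So $K_d=0$ for $d<2n-1$ by Theorem~\ref{thm:C}~(i).

Let $d=2n-1$. By Theorems~\ref{thm:B} and \ref{thm:C}, a nontrivial character contributes $\sG_n(\kappa_\chi)$ if it factors through a value group, and zero otherwise. In case (ii), the nontrivial valuations of $F$ are its finite places. In case (i), those which are trivial on $\overline{\Q}$ are the points of $C$. Consider a valuation which is nontrivial on $\overline{\Q}$ and whose value group has a character of order $n$. This value group is not divisible, so it has larger rational rank than that of $\overline{\Q}$. By Abhyankar's inequality the residue field is algebraic over a finite field. Its general linear groups are locally finite, so its $\sG_n$ vanishes in characteristic zero.

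In both cases, then, the nontrivial characters which occur have the form $a\mapsto\zeta^{v(a)}$. Here $v$ is a point of $C$ or a finite place, and $\zeta$ is one of the $n-1$ primitive $n$th roots of unity. Only finitely many of these characters are nontrivial on a given $a\in F^\times$. Hence the natural map $K_d\to\prod_{\chi\neq1}N_\chi$ lands in the direct sum. The map to the direct sum is an isomorphism after localizing at each character, so it is an isomorphism. This proves (i), and with Lemma~\ref{lem:finite} it proves (ii).
\end{proof}

\end{document}
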